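\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{stepsa}{Step}
\newtheorem{stepsb}{Step}
\newtheorem{stepsc}{Step}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\oQ{\overline{\mathbb{Q}}}
\newcommand\bbk{\Bbbk}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cP{\mathcal{P}}
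\newcommand\bE{\mathbf{E}}
\newcommand\bM{\mathbf{M}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CC}{C}
\DeclareMathOperator{\KK}{K}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\Had}{Had}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\title[Twisted homology and Hilbert's third problem]{Twisted homology of orthogonal groups, with applications to Hilbert's third problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In its modern form, Hilbert's third problem asks whether volume and Dehn invariants classify
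polytopes up to scissors congruence.  Sydler and Jessen showed that they do for Euclidean
polytopes of dimension at most $4$.  We prove that they do in every dimension for Euclidean
polytopes with algebraic vertices, and that they classify arbitrary Euclidean polytopes up to
scissors congruence after multiplication by a cube.  For spherical and hyperbolic polytopes
with algebraic vertices, we prove Goncharov's conjectural formula for the cohomology of the
Dehn complex in terms of algebraic K-theory.  The proofs use theorems of Borel type for
discrete orthogonal groups, along with a twisted stability theorem whose stable value we compute.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

There are two standard ways to get at the homology of a classical group with twisted
coefficients.  One can let the rank grow, in which case the homology with polynomial
coefficients stabilizes \cite{Dwyer, RWW, Putman}.  One can also work over an arithmetic ring,
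where theorems of Borel relate it to continuous cohomology \cite{Borel, BW}.  Putman
\cite{Putman} brought these two themes together for congruence subgroups of $\GL_n$.
Here we apply both of them to orthogonal groups.  By work of Dupont and Sah
\cite{DupontFlag, DupontSah}, the twisted homology of these groups controls Hilbert's third problem.

\subsection{Scissors congruence}

A {\em polytope} in $\R^n$ is a finite union of $n$-dimensional convex polytopes.  Two polytopes
are {\em scissors congruent} if one can be cut into finitely many polytopes that can be
reassembled by isometries to form the other.  Let $\cP(\R^n)$ be the abelian group with a
generator $[P]$ for each polytope, subject to the relations that $[P]$ is invariant under
isometries and additive under dissection.  By a theorem of Zylev, $[P]=[Q]$ if and only if
$P$ and $Q$ are scissors congruent; see \cite[Chapter 1]{SahBook}.

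\subsection{Dehn invariants}

Let $\bbk = \oQ \cap \R$ be the field of real algebraic numbers, and let $F$ be either $\R$ or
$\bbk$.  A {\em cone} in $F^r$ is the set of nonnegative linear combinations of finitely many vectors.

\begin{definition}
The {\em group of angles} $\cA_r(F)$ is the $\Q$-vector space with a generator $[C]$ for each
$r$-dimensional cone $C \subset F^r$, subject to the following relations: $[C]$ is invariant
under $\OO(r,F)$, is additive under dissection, and is zero if $C$ contains a line.
\end{definition}

This is the rationalized reduced scissors congruence group of the sphere $S^{r-1}$.  We have
$\cA_0(F) = \Q$ and $\cA_2(\R) = \R/\Q\pi$, and $\cA_r(F)=0$ for $r$ odd.

If $\sigma$ is a face of a convex polytope or cone $P$, its {\em angle} $\angle(\sigma,P)$ is the
cone of vectors that are orthogonal to $\sigma$ and point into $P$ from a relative interior point
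of $\sigma$.  For a convex polytope $P \subset \R^n$ and $1 \leq q \leq n$, set
\[D_q(P) = \sum_{\dim \sigma = q} \vol_q(\sigma) \otimes [\angle(\sigma,P)] \in \R \otimes_{\Q} \cA_{n-q}(\R).\]
These extend to homomorphisms on $\cP(\R^n)$ called the {\em Dehn invariants}.  The last one,
$D_n$, is the volume.  For $n=3$, Dehn \cite{Dehn} used $D_1$ to show that a regular tetrahedron
is not scissors congruent to a cube.

The {\em generalized Hilbert's third problem} asks whether polytopes with the same Dehn
invariants are scissors congruent.  The answer is classical for $n \leq 2$.  Sydler \cite{Sydler}
proved that it is positive for $n=3$, and Jessen \cite{Jessen4} did so for $n=4$.  As far as we
know, there has been no classification in any dimension $n \geq 5$, even for polytopes with
rational vertices.  See \cite{SahBook, DupontBook} for the history.

\subsection{Algebraic polytopes}

Say that a polytope has {\em algebraic normals} if it is a finite union of convex polytopes each
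of whose facets has a normal vector in $\bbk^n$.  This includes all polytopes with algebraic
vertices, but the positions of the facets are allowed to be transcendental.  Let
$\cP^{\mathrm{alg}}(\R^n)$ be the subgroup of $\cP(\R^n)$ generated by these polytopes.  Our first
theorem solves the problem for them.

\begin{maintheorem}
\label{maintheorem:algebraic}
For all $n \geq 1$, two polytopes in $\R^n$ with algebraic normals are scissors congruent if and
only if they have the same Dehn invariants $D_1,\ldots,D_n$.  Moreover, these invariants give an isomorphism
\[\cP^{\mathrm{alg}}(\R^n) \cong \bigoplus_{q=1}^n \R \otimes_{\Q} \cA_{n-q}(\bbk).\]
\end{maintheorem}

\begin{remark}
We have $D_{q+1}(P \times [0,1]) = D_q(P)$; see Lemma \ref{lemma:prism}.  For $n$ even,
Theorem \ref{maintheorem:algebraic} thus implies that $P \mapsto P \times [0,1]$ induces an
isomorphism $\cP^{\mathrm{alg}}(\R^{n-1}) \cong \cP^{\mathrm{alg}}(\R^n)$.
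\end{remark}

\subsection{Arbitrary polytopes}

With no restriction on the polytopes, we solve the problem stably.

\begin{maintheorem}
\label{maintheorem:stable}
For all $n \geq 1$, two polytopes $P$ and $Q$ in $\R^n$ have the same Dehn invariants if and only if
$P \times [0,1]^{n-1}$ and $Q \times [0,1]^{n-1}$ are scissors congruent.
\end{maintheorem}

\begin{remark}
We do not know how to remove the cube, so we do not settle the original problem for polytopes with
transcendental normals.  By Theorem \ref{maintheorem:stable}, a positive answer in all dimensions
is equivalent to a cancellation law: if $P \times [0,1]$ and $Q \times [0,1]$ are scissors congruent,
then so are $P$ and $Q$.
\end{remark}

\subsection{Twisted coefficients}

Both theorems come down to the homology of the discrete group $\OO(n,F)$ with coefficients in the
exterior powers $\wedge^i F^n$, where $0<i<n$.  For $F = \bbk$ this homology vanishes.  For $F=\R$
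it does not.  For instance, Dupont--Sah \cite{DupontSah} showed that $\HH_1(\SO(3);\R^3)$ is the
space $\Omega^1$ of K\"ahler differentials of $\R$ over $\Q$.

Write $\OO(n)$ for $\OO(n,\R)$ and $\OO$ for the union of these groups.  Set
$\Omega^t = \wedge_{\R}^t \Omega^1$ and
\[\bM_{i,t} = \colim_n \HH_t(\OO(n);\wedge^i \R^n).\]
Orthogonal direct sum and the wedge product make $\bM = \bigoplus \bM_{i,t}$ into a bigraded $\R$-algebra.

\begin{maintheorem}
\label{maintheorem:twisted}
The map $\HH_t(\OO(n);\wedge^i \R^n) \rightarrow \bM_{i,t}$ is an isomorphism for $n \geq t+i+1$
and a surjection for $n=t+i$.  There is an isomorphism of bigraded algebras
\[\bM \cong \HH_{\ast}(\OO;\R) \otimes_{\R} \wedge^{\ast}_{\R}\left(\Omega^1 \oplus \Omega^3 \oplus \Omega^5 \oplus \cdots\right),\]
where $\HH_t(\OO;\R)$ has bidegree $(0,t)$ and $\Omega^t$ has bidegree $(2,t)$.
\end{maintheorem}

The closest earlier results are those of Djament--Vespa \cite{DjamentVespa} and Djament
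\cite{Djament}, who computed stable twisted homology for split orthogonal groups.  Like them,
we compare the group with the functor of all quadratic forms.  We extract twisted coefficients from
Eilenberg--MacLane spaces in the manner of Randal-Williams \cite{RW}, and our range comes
from Sah's stability theorem for constant coefficients \cite{SahStability}.  For related
calculations involving K\"ahler differentials, see Cathelineau \cite{CathelineauTangent}.

For Theorem \ref{maintheorem:stable}, the important point is that $\bM$ is a {\em free}
algebra over $\HH_{\ast}(\OO;\R)$ on classes that come from rotations of the plane.  Because of this,
a spectral sequence with many unknown terms turns into a polynomial de Rham complex.

\subsection{Spherical and hyperbolic polytopes}

Let $X$ stand for either spherical or hyperbolic geometry.  Set $\cP_{\bbk}(S^{n-1}) = \cA_n(\bbk)$,
and let $\cP_{\bbk}(H^{n-1})$ be the rationalized scissors congruence group of compact polytopes in
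hyperbolic space over $\bbk$.  The formula $[P] \mapsto \sum_{\sigma} [\sigma] \otimes [\angle(\sigma,P)]$
defines the Dehn invariant
\[\Delta\colon \cP_{\bbk}(X^{n-1}) \longrightarrow \bigoplus_{0<a<n} \cP_{\bbk}(X^{a-1}) \otimes \cA_{n-a}(\bbk).\]
For $n$ even, this is the first differential in the {\em Dehn complex} $\cD^{\bullet}(X^{n-1})$.  For $i \geq 1$,
\[\cD^i(X^{n-1}) = \bigoplus_{n_1+\cdots+n_i=n} \cP_{\bbk}(X^{n_1-1}) \otimes \cA_{n_2}(\bbk) \otimes \cdots \otimes \cA_{n_i}(\bbk),\]
where the $n_j$ are positive and even.  The differential is the alternating sum of the maps obtained
by applying $\Delta$ to one factor.

\begin{maintheorem}
\label{maintheorem:goncharov}
Let $m \geq 1$.  Set $\epsilon = (-1)^m$ in the spherical case and $\epsilon = (-1)^{m+1}$ in the
hyperbolic case.  Then
\[\HH^i(\cD^{\bullet}(X^{2m-1})) \cong \begin{cases}
\left(\KK_{2m-1}(\oQ) \otimes \Q\right)^{\epsilon} & \text{if $i=1$},\\
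0 & \text{if $i \geq 2$},\end{cases}\]
where the superscript denotes the $\epsilon$-eigenspace of complex conjugation.
\end{maintheorem}

Goncharov \cite{Goncharov} introduced the Dehn complex and conjectured that its $i^{\text{th}}$
cohomology is an eigenspace in the weight $m$ part of $\KK_{2m-i}$.  For $\oQ$ these groups vanish
rationally when $i \geq 2$, so Theorem \ref{maintheorem:goncharov} is his formula for algebraic
polytopes.  The case $m=2$ follows from work of Dupont, Sah, and Suslin; see \cite{DupontBook}.
Goncharov used mixed Tate motives to construct maps from the kernel of $\Delta$ to
$\KK_{2m-1}(\oQ) \otimes \Q$.  We do not compare our isomorphism with his maps.

The link between the Dehn complex and the homology of orthogonal groups was developed by
Cathelineau \cite{CathelineauBar} and Campbell--Zakharevich \cite{CampbellZakharevich}.  Our
observation is that over $\bbk$, a theorem of Borel--Yang \cite{BorelYang} leaves a gap in this
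homology that forces the relevant differentials to vanish.\footnote{We understand that the theorem
of Borel--Yang plays a similar role in work of Kupers, Rudenko, and Sierra on general linear
groups and multiple polylogarithms over number fields.}

\begin{remark}
By Borel's theorem \cite{Borel}, the K-groups in Theorem \ref{maintheorem:goncharov} are detected for
$m \geq 2$ by the regulators of all the embeddings $\oQ \rightarrow \C$.  Whether the volume alone
detects the kernel of $\Delta$ is a question about transcendence that we do not address.
\end{remark}

\begin{example}
By Theorem \ref{maintheorem:algebraic}, we have
$\cP^{\mathrm{alg}}(\R^5) \cong \R \otimes_{\Q} (\Q \oplus \cA_2(\bbk) \oplus \cA_4(\bbk))$.  By
Theorem \ref{maintheorem:goncharov}, the last summand fits into an exact sequence
\[0 \longrightarrow \left(\KK_3(\oQ) \otimes \Q\right)^{+} \longrightarrow \cA_4(\bbk) \longrightarrow \cA_2(\bbk) \otimes \cA_2(\bbk) \longrightarrow 0.\]
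Thus $\KK_3(\oQ)$ appears in the scissors congruence group of Euclidean $5$-space.
\end{example}

\subsection{Outline}
In \S \ref{section:flags} and \S \ref{section:hadwiger} we translate polytopes into homology.
Theorem \ref{maintheorem:algebraic} is proved in \S \ref{section:algebraic}.  Theorems
\ref{maintheorem:twisted} and \ref{maintheorem:stable} are proved in \S \ref{section:stabilityone}
and \S \ref{section:stabilitytwo}, and Theorem \ref{maintheorem:goncharov} in \S \ref{section:noneuclidean}.

\subsection{Conventions}
Groups are discrete, except in continuous cohomology $\HH^{\ast}_c$.  Unadorned tensor products are
over $\Q$, and exterior powers of an $F$-vector space are over $F$.  We will often use Shapiro's
lemma and the triviality of inner automorphisms on homology \cite[Chapter III]{Brown}.  The latter gives
the {\em center kills} lemma: if a central element of $G$ acts by $-1$ on a $\Q[G]$-module $M$, then
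$\HH_{\ast}(G;M)=0$.

\section{Background I: cones and flags}
\label{section:flags}

The material in this section and the next is known, and \cite[Chapters 2--4]{DupontBook} is a
reference for it.  The field $F$ is $\R$ or $\bbk$.  Both are real closed.

\subsection{Flags}
A {\em Euclidean space} is a finite-dimensional $F$-vector space with a positive definite form.  A
{\em Lorentzian space} is one with a form of signature $(n-1,1)$, along with a choice of one half of
its set of negative vectors.  Vectors in this half are called {\em future}.  Let $V$ be a space of either
kind and of dimension $n$.  We use the following notation.
\begin{itemize}
\item $G(V)$ is the group of isometries of $V$.  In the Lorentzian case they must preserve the
future vectors.
\item $\ori(V)$ is the $1$-dimensional $\Q$-vector space spanned by the orientations of $V$, with
opposite orientations summing to zero.  The group $G(V)$ acts on it by the determinant.
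\item A subspace $U \subset V$ is {\em admissible} if it is nonzero and, in the Lorentzian case, contains
a future vector.  Then $U^{\perp}$ is Euclidean and $\ori(V) = \ori(U) \otimes \ori(U^{\perp})$.
\end{itemize}
A {\em flag} of length $\ell$ is a chain $U_1 \subsetneq \cdots \subsetneq U_{\ell} = V$ of admissible
subspaces.  Let $\Fl_{\ell}(V)$ be the direct sum of one copy of $\ori(V)$ for each flag of length $\ell$.
This is a chain complex with differential $\sum_{j=1}^{\ell-1} (-1)^{j-1} d_j$, where $d_j$ deletes $U_j$.
We let $\Fl_{\bullet}(0)$ be $\Q$ in degree $0$.  Define
\[\St(V) = \HH_n(\Fl_{\bullet}(V)) \subset \Fl_n(V).\]
This is the Steinberg module, twisted by the orientation character.

\subsection{Cones}
Cones in a Lorentzian space are required to be generated by future vectors, so they are the same thing
as compact convex hyperbolic polytopes.  Let $C \subset V$ be an $n$-dimensional cone that contains no line.
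A chain of faces $\sigma_1 \subset \cdots \subset \sigma_n = C$ with $\dim \sigma_j = j$ spans a flag.  It
also determines an orientation of $V$, given by a basis whose $j^{\text{th}}$ vector lies in the
relative interior of $\sigma_j$.  Let $\langle C \rangle \in \Fl_n(V)$ be the sum of these oriented flags.
If $C$ contains a line, set $\langle C \rangle = 0$.

\begin{theorem}[{Solomon--Tits, Dupont; see \cite[Chapters 2--3]{DupontBook}}]
\label{theorem:steinberg}
The homology of $\Fl_{\bullet}(V)$ is concentrated in degree $n$.  The space $\St(V)$ is generated by
the elements $\langle C \rangle$.  The only relations are that $\langle C \rangle$ is additive under
dissection and vanishes if $C$ contains a line.
\end{theorem}

Set $\cP(V) = \HH_0(G(V);\St(V))$.  For $V$ Euclidean this is $\cA_n(F)$, and for $V$ Lorentzian over $\bbk$
it is $\cP_{\bbk}(H^{n-1})$.\footnote{We use the notation $\cP(V)$ only here and in \S \ref{section:noneuclidean}.
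The notation $\cP(\R^n)$ always refers to the group of Euclidean polytopes from the introduction.}

\subsection{Cutting flags}
For $0<a<n$, define
\[\delta_a\colon \Fl_{\bullet}(V) \longrightarrow \bigoplus_{\dim U = a} \Fl_{\bullet}(U) \otimes \Fl_{\bullet}(U^{\perp})\]
as follows.  A flag with no term of dimension $a$ goes to $0$.  If $U = U_s$ has dimension $a$, then the flag goes to
\[(U_1 \subset \cdots \subset U_s) \otimes (U_{s+1} \cap U^{\perp} \subset \cdots \subset U_{\ell} \cap U^{\perp}).\]
This is a $G(V)$-equivariant chain map.  A chain of faces of $C$ passing through $\sigma$ is the same as a
chain of faces of $\sigma$ together with one of $\angle(\sigma,C)$, so
\begin{equation}
\label{eqn:cut}
\delta_a \langle C \rangle = \sum_{\dim \sigma = a} \langle \sigma \rangle \otimes \langle \angle(\sigma,C) \rangle.
\end{equation}
The maps $\delta_a$ therefore induce the Dehn invariant $\Delta$ on $\cP(V)$.

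\section{Background II: Hadwiger invariants}
\label{section:hadwiger}

In this section $V$ is a Euclidean space of dimension $n \geq 1$.

\subsection{Translations}
Let $\Pi(V)$ be the group generated by the polytopes in $V$ modulo dissection and translation.  Thus
$\cP(\R^n) = \HH_0(\OO(n);\Pi(\R^n))$.

For $1 \leq q \leq n$, let $\Fl_{\ell}(V;\wedge^q)$ be the direct sum over all flags of length $\ell$ of
$\wedge^q U_1 \otimes \ori(V)$.  This is again a chain complex, where $d_1$ uses the inclusion
$\wedge^q U_1 \subset \wedge^q U_2$.  It vanishes above degree $n-q+1$.  Let $L_q(V)$ be its homology in
that degree.

A $q$-dimensional face $\sigma$ of a convex polytope $P$ is parallel to a subspace $U$, and its volume is
an element $\omega_{\sigma} \in \wedge^q U \otimes \ori(U)$.  Identify flags in $U^{\perp}$ with flags in
$V$ that start at $U$.  The {\em Hadwiger invariant} of $P$ is
\[\Had_q(P) = \sum_{\dim \sigma = q} \omega_{\sigma} \otimes \langle \angle(\sigma,P) \rangle \in \Fl_{n-q+1}(V;\wedge^q).\]

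\begin{theorem}[{Jessen--Thorup \cite{JessenThorup}, Sah \cite{SahBook}, Dupont \cite{DupontFlag}}]
\label{theorem:hadwiger}
The homology of $\Fl_{\bullet}(V;\wedge^q)$ is concentrated in degree $n-q+1$, and the Hadwiger
invariants give an isomorphism $\Pi(V) \cong \bigoplus_{q=1}^n L_q(V)$.
\end{theorem}

See also \cite[Chapters 3--4]{DupontBook}.  Taking coinvariants, we get
\begin{equation}
\label{eqn:weights}
\cP(\R^n) \cong \bigoplus_{q=1}^n \HH_0(\OO(n);L_q(\R^n)).
\end{equation}

\subsection{From real to algebraic numbers}
We only need to quote Theorems \ref{theorem:steinberg} and \ref{theorem:hadwiger} over $\R$.

\begin{lemma}
\label{lemma:tarski}
Theorems \ref{theorem:steinberg} and \ref{theorem:hadwiger} over $\R$ imply the same theorems over $\bbk$.
Also, the map $\cA_r(\bbk) \rightarrow \cA_r(\R)$ is injective.
\end{lemma}
\begin{proof}
The flag complexes over $\bbk$ are subcomplexes of those over $\R$.  In each case we are given an
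element defined over $\bbk$.  We know that over $\R$ it is a boundary, or the invariant of a
combination of cones or polytopes, or a combination of defining relations, and we want the same to
hold over $\bbk$.  Fix the number of terms in the real expression, their rational coefficients, and
the number of vectors needed to describe each term.  The existence of such an expression is then a
first-order statement about ordered fields with parameters in $\bbk$.  By Tarski's theorem, it holds
in $\bbk$ since it holds in $\R$.
\end{proof}

\subsection{A resolution}
We next put Theorem \ref{theorem:hadwiger} into a form that is natural in $V$.  This is a version of the
Lusztig exact sequence used in \cite{DupontFlag, DupontSah}.  For $0 \leq i \leq r$, define
\[C_r^i(V) = \bigoplus_{\substack{W \subset V \\ \dim W = r-i}} \St(W) \otimes \wedge^i W^{\perp}.\]
If $\rho$ is a ray, let $u_{\rho}$ be its unit vector.  Define $\partial\colon C^i_r(V) \rightarrow C_r^{i+1}(V)$ by
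\begin{equation}
\label{eqn:differential}
\partial(\langle C \rangle \otimes \eta) = \sum_{\rho} \langle \angle(\rho,C) \rangle \otimes (u_{\rho} \wedge \eta),
\end{equation}
where $C$ contains no line and $\rho$ ranges over its $1$-dimensional faces.  This is well defined by
\eqref{eqn:cut}.  It is natural under isometric embeddings $V \rightarrow V'$.

\begin{lemma}
\label{lemma:resolution}
Let $1 \leq q \leq n$ and $r=n-q$.  There is an exact sequence of $G(V)$-modules
\[0 \longrightarrow L_q(V) \longrightarrow C_r^0(V) \stackrel{\partial}{\longrightarrow} C_r^1(V)
\stackrel{\partial}{\longrightarrow} \cdots \stackrel{\partial}{\longrightarrow} C_r^r(V) \longrightarrow 0.\]
The first map takes $\Had_q(P)$ to $\sum_{\dim \sigma = q} \langle \angle(\sigma,P) \rangle \otimes \vol_q(\sigma)$.
\end{lemma}
\begin{proof}
Filter $\Fl_{\bullet}(V;\wedge^q)$ by the dimension of $U_1$.  The associated graded is the direct sum over
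subspaces $U$ of the complexes $\wedge^q U \otimes \ori(U) \otimes \Fl_{\bullet-1}(W)$, where $W = U^{\perp}$.
By Theorem \ref{theorem:steinberg}, such a complex has homology $\wedge^q U \otimes \ori(U) \otimes \St(W)$,
in degree $\dim W+1$.  These homology groups thus form a complex with the same homology as
$\Fl_{\bullet}(V;\wedge^q)$, and its differential is induced by $d_1$.

If $\dim W = r-i$, then $\dim U = q+i$, and the Hodge star identifies $\wedge^q U \otimes \ori(U)$ with
$\wedge^i U$.  The terms of our complex are therefore the $C^i_r(V)$.  By \eqref{eqn:cut}, the map $d_1$
is a sum over the rays $\rho$ of a cone $C \subset W$.  The term for $\rho$ replaces $C$ by $\angle(\rho,C)$
and includes $\wedge^q U$ into $\wedge^q(U \oplus F u_{\rho})$.  The Hodge star turns this inclusion into the
wedge product with $u_{\rho}$.  The differential is thus \eqref{eqn:differential}, up to a sign that depends
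only on the degree.  The lemma now follows from Theorem \ref{theorem:hadwiger}.
\end{proof}

\subsection{Spectral sequence}
For all $n$ and $r$, the hyperhomology of $\OO(n,F)$ with coefficients in $C_r^{\bullet}(F^n)$ is computed
by a spectral sequence with
\begin{equation}
\label{eqn:ss}
E_1^{i,t} = \HH_t(\OO(n,F);C_r^i(F^n)) \quad \text{and} \quad d_a\colon E_a^{i,t} \rightarrow E_a^{i+a,t+a-1}.
\end{equation}
Assume that $q=n-r \geq 1$.  By Lemma \ref{lemma:resolution}, it converges to $\HH_{t-i}(\OO(n,F);L_q(F^n))$.
The orthogonal group acts transitively on subspaces of a given dimension, so Shapiro's lemma and the
K\"unneth formula give
\begin{equation}
\label{eqn:e1}
E_1^{i,\ast} \cong \HH_{\ast}(\OO(r-i,F);\St(F^{r-i})) \otimes \HH_{\ast}(\OO(q+i,F);\wedge^i F^{q+i}).
\end{equation}
The columns with $i$ odd vanish by the center kills lemma.  The edge map
\begin{equation}
\label{eqn:edge}
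\HH_0(\OO(n,F);L_q(F^n)) \longrightarrow E_1^{0,0} = F \otimes \cA_r(F)
\end{equation}
takes $\Had_q(P)$ to $D_q(P)$.  In view of \eqref{eqn:weights}, the generalized Hilbert's third problem asks
whether \eqref{eqn:edge} is injective for $F=\R$.

\subsection{Prisms}
Use Lemma \ref{lemma:resolution} to regard $\Had_q(P)$ as an element of $C^0_{n-q}(V)$.

\begin{lemma}
\label{lemma:prism}
For a polytope $P \subset \R^n$, we have $\Had_1(P \times [0,1]) = 0$.  For $q \geq 1$, the element
$\Had_{q+1}(P \times [0,1])$ is the image of $\Had_q(P)$ in $C^0_{n-q}(\R^{n+1})$.  In particular,
$D_{q+1}(P \times [0,1]) = D_q(P)$.
\end{lemma}
\begin{proof}
We can assume that $P$ is convex.  For a face $\sigma$ of $P$, the angles at $\sigma \times 0$ and
$\sigma \times 1$ together form a cone that contains a line, so their contributions cancel.  The face
$\sigma \times [0,1]$ has the same volume and angle as $\sigma$.  This proves the second assertion, and it
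shows that $\Had_1(P \times [0,1])$ is the sum of $\langle \angle(v,P) \rangle \otimes 1$ over the vertices $v$
of $P$.  In this sum, each chain of faces $v \subset e \subset \cdots \subset P$ cancels the chain that starts at
the other endpoint of the edge $e$.
\end{proof}

\section{Borel vanishing and algebraic polytopes}
\label{section:algebraic}

\subsection{Vanishing}
The following lemma is a form of a theorem of Borel; see \cite[Chapter XIII]{BW}, and see
\cite{BorelYang, BaderSauer} for generalizations.  The case we need has a short proof.

\begin{lemma}
\label{lemma:borel}
Let $\mathbf{G}$ be a simply connected absolutely almost simple group over a number field $K$.  Let $w$ be
a real place such that $\mathbf{G}(K_w)$ is compact, and let $E$ be a nontrivial irreducible unitary
representation of $\mathbf{G}(K_w)$.  Then $\HH_{\ast}(\mathbf{G}(K);E)=0$.
\end{lemma}
\begin{proof}
Let $G_{\infty}$ be the product of the $\mathbf{G}(K_v)$ over the archimedean places.  Fix an embedding of
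$\mathbf{G}$ into a general linear group.  For a finite set $S$ of finite places, let $\Gamma_S$ be the
group of $S$-integral points.  Since $\mathbf{G}$ is anisotropic over $K$, this is a cocompact lattice in
$G_S = G_{\infty} \times \prod_{v \in S} \mathbf{G}(K_v)$.  The space $L^2(\Gamma_S \backslash G_S)$ is thus a
Hilbert sum of irreducible representations $\pi = \pi_{\infty} \otimes \bigotimes_{v \in S} \pi_v$.
Matsushima's formula \cite[\S XIII.1]{BW} says that
\[\HH^{\ast}(\Gamma_S;E^{\ast}) \cong \bigoplus_{\pi} \HH_c^{\ast}(G_{\infty};\pi_{\infty} \otimes E^{\ast})
\otimes \bigotimes_{v \in S} \HH_c^{\ast}(\mathbf{G}(K_v);\pi_v),\]
where in this proof tensor products are over $\C$.

The constant functions contribute nothing, since the compact normal subgroup $\mathbf{G}(K_w)$ of
$G_{\infty}$ has no invariants in $E^{\ast}$.  Let $s$ be the number of $v \in S$ with $\mathbf{G}(K_v)$
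noncompact.  For such a $v$, strong approximation \cite[Theorem 7.12]{PlatonovRapinchuk} says that
$\Gamma_S \cdot \mathbf{G}(K_v)$ is dense in $G_S$, so a $\mathbf{G}(K_v)$-invariant function is constant.  For
every other $\pi$ we therefore have $\HH^0_c(\mathbf{G}(K_v);\pi_v)=0$ at each of these $s$ places.

It follows that $\HH^t(\Gamma_S;E^{\ast})=0$ for $t<s$, and dually $\HH_t(\Gamma_S;E)=0$.  The group
$\mathbf{G}(K)$ is the increasing union of the $\Gamma_S$, and $s$ tends to infinity since $\mathbf{G}(K_v)$ is
noncompact for almost all $v$.  Homology commutes with increasing unions, so we are done.
\end{proof}

\begin{proposition}
\label{proposition:vanishing}
For $0<i<m$, we have $\HH_{\ast}(\OO(m,\bbk);\wedge^i \bbk^m)=0$.
\end{proposition}
\begin{proof}
For $m=2$ this is the center kills lemma, so assume that $m \geq 3$.  Since $\bbk$ is real closed, the map
$\Spin(m,\bbk) \rightarrow \OO(m,\bbk)$ has finite kernel and its image has index $2$.  Also, $\Spin(m,\bbk)$
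is the union of the groups $\Spin(m,K)$ for number fields $K \subset \R$.  After extending scalars to $\C$, it is
thus enough to show that $\HH_{\ast}(\Spin(m,K);\wedge^i \C^m)=0$.

The representation $\wedge^i \C^m$ of the compact group $\Spin(m,\R)$ has no invariants.  For $m \neq 4$, apply
Lemma \ref{lemma:borel} to its irreducible summands.  For $m=4$, we have $\Spin(4) = \Spin(3) \times \Spin(3)$ over $\Q$.
Each irreducible summand is an external tensor product with a nontrivial factor, and we apply
Lemma \ref{lemma:borel} and the K\"unneth formula.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem \ref{maintheorem:algebraic}]
Let $1 \leq q \leq n$ and take $F = \bbk$ in \eqref{eqn:e1}.  Since $q \geq 1$, Proposition
\ref{proposition:vanishing} shows that all the columns with $i>0$ vanish.  The edge map \eqref{eqn:edge} is
therefore an isomorphism.  Set $L'_q = L_q(\bbk^n) \otimes_{\bbk} \R$.  This is the subspace of $L_q(\R^n)$
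consisting of cycles supported on flags defined over $\bbk$.  Extending scalars, we get an isomorphism
\begin{equation}
\label{eqn:algebraicedge}
\HH_0(\OO(n,\bbk);L'_q) \cong \R \otimes \cA_{n-q}(\bbk).
\end{equation}

If $P$ has algebraic normals, then $\Had_q(P) \in L'_q$, and \eqref{eqn:algebraicedge} takes this element
to $D_q(P)$.  Here Lemma \ref{lemma:tarski} lets us regard $\R \otimes \cA_{n-q}(\bbk)$ as a subspace of
$\R \otimes \cA_{n-q}(\R)$.  Consider an integer combination $x$ of such polytopes whose Dehn invariants
vanish.  By \eqref{eqn:algebraicedge}, each $\Had_q(x)$ vanishes in $\HH_0(\OO(n,\bbk);L'_q)$, and hence
in $\HH_0(\OO(n);L_q(\R^n))$.  By \eqref{eqn:weights}, we have $x=0$ in $\cP(\R^n)$.  This proves injectivity,
and with Zylev's theorem it proves the first assertion.

By Theorem \ref{theorem:hadwiger} over $\bbk$, each element of the summand $L_q(\bbk^n)$ is represented by a
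combination of polytopes with algebraic vertices.  Dilating by a real number $\lambda>0$ keeps the normals algebraic
and multiplies $\Had_q$ by $\lambda^q$.  All of $\bigoplus_q L'_q$ is thus represented by combinations of polytopes with
algebraic normals, and surjectivity follows from \eqref{eqn:algebraicedge}.
\end{proof}

\section{Stability I: twisted homology of orthogonal groups}
\label{section:stabilityone}

In this section and the next, $F=\R$.  Our one input about stability is the following.

\begin{theorem}[{Sah \cite{SahStability}}]
\label{theorem:sah}
The map $\HH_t(\OO(n);\Q) \rightarrow \HH_t(\OO;\Q)$ is an isomorphism for $t<n$ and a surjection for $t=n$.
\end{theorem}

\subsection{Tensor powers over the rationals}
For a finite set $J$ and a Euclidean space $V$, define
\[R_J = \bigotimes_{j \in J} \R, \qquad T_J(V) = \bigotimes_{j \in J} V, \qquad B_J = \bigoplus_{\mu} \bigotimes_{e \in \mu} \R.\]
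Here $\mu$ ranges over the partitions of $J$ into $2$-element subsets, and we emphasize that the tensor
products are over $\Q$.  The space $T_J(V)$ is a free module over the ring $R_J$.  The space $B_J$ is also an
$R_J$-module: the factor of $R_J$ indexed by $j$ acts on the factor indexed by the pair containing $j$.
There is an $R_J$-linear contraction map
\[c\colon T_J(V) \rightarrow B_J, \qquad c\Big(\bigotimes_{j} v_j\Big) = \sum_{\mu} \bigotimes_{\{j,k\} \in \mu} (v_j \cdot v_k),\]
which is invariant under isometries.

\begin{proposition}
\label{proposition:contraction}
The map $c_{\ast}\colon \HH_t(\OO(n);T_J(\R^n)) \rightarrow \HH_t(\OO;\Q) \otimes B_J$ is an isomorphism for
$t+|J|<n$ and a surjection for $t+|J|=n$.
\end{proposition}
\begin{proof}
Let $V = \R^n$ and $J = \{1,\ldots,N\}$.  Let $Y_{\bullet}$ be the nerve of the additive group $\Q$.  This is
a simplicial vector space with $Y_p = \Q^p$.  For $\mathbf{p} = (p_1,\ldots,p_N)$, set
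$|\mathbf{p}| = p_1+\cdots+p_N$ and
\[Y_{\mathbf{p}} = Y_{p_1} \oplus \cdots \oplus Y_{p_N} \quad \text{and} \quad S_{\mathbf{p}} = \R \otimes \Sym^2(Y_{\mathbf{p}}).\]
We think of $S_{\mathbf{p}}$ as the symmetric real matrices of size $|\mathbf{p}|$.  Let
$S^+_{\mathbf{p}} \subset S_{\mathbf{p}}$ be the submonoid of positive semidefinite matrices.  These are all
$N$-fold simplicial objects, and taking Gram matrices defines an $\OO(n)$-invariant simplicial map
\[V \otimes Y_{\mathbf{p}} \rightarrow S^+_{\mathbf{p}}, \qquad \sum_a v_a \otimes y_a \mapsto \sum_{a,b} (v_a \cdot v_b) \otimes y_a y_b.\]
The realization of $V \otimes Y_{\bullet}$ is $B(V^N)$.  Passing to homotopy orbits, we obtain maps
\begin{equation}
\label{eqn:gram}
B(V^N \rtimes \OO(n)) \longrightarrow |S^+_{\bullet}| \times B\OO \longrightarrow |S_{\bullet}| \times B\OO.
\end{equation}

\begin{stepsa}
On rational homology, the composition \eqref{eqn:gram} is an isomorphism in degrees less than $n$ and a
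surjection in degree $n$.
\end{stepsa}

Suppose that $|\mathbf{p}| \leq n$.  The orbits of $\OO(n)$ on $V \otimes Y_{\mathbf{p}} = V^{|\mathbf{p}|}$ correspond
bijectively to their Gram matrices in $S^+_{\mathbf{p}}$.  Each stabilizer is conjugate to $\OO(k)$ for some
$k \geq n-|\mathbf{p}|$.  By Theorem \ref{theorem:sah}, in simplicial degree $\mathbf{p}$ the relative homology of the
first map in \eqref{eqn:gram} vanishes in degrees at most $n-|\mathbf{p}|$.  This last statement is vacuously true for
$|\mathbf{p}|>n$.  After realization, the relative homology thus vanishes in degrees at most $n$.

The second map in \eqref{eqn:gram} is a weak equivalence.  Indeed, the diagonal of $S^+_{\bullet}$ is a connected
simplicial commutative monoid, the diagonal of $S_{\bullet}$ is its levelwise group completion, and such a monoid is
weakly equivalent to its group completion \cite{Quillen}.

\begin{stepsa}
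The map $c_{\ast}$ in degree $t$ is a direct summand of the map induced by \eqref{eqn:gram} in degree $t+N$.
\end{stepsa}

The only nonzero homotopy group of $Y_{\bullet}$ is $\pi_1 = \Q$.  Thus $\Sym^2(Y_{\bullet})$ is contractible, and
the only nonzero homotopy group of $Y_{\bullet} \otimes Y_{\bullet}$ is $\pi_2 = \Q$.  It follows that $|S_{\bullet}|$
is a product of Eilenberg--MacLane spaces $K(\R,2)$, one for each pair $j<k$ in $J$.  Hence
\[\HH_{\ast}(|S_{\bullet}|;\Q) = \Sym^{\ast}_{\Q}\Big(\bigoplus_{j<k} \R\Big) \quad \text{and} \quad
\HH_{\ast}(B(V^N);\Q) = \bigotimes_{j \in J} \wedge^{\ast}_{\Q} V.\]

Choose distinct primes $\ell_1,\ldots,\ell_N$.  Multiplying the $j^{\text{th}}$ summand of $Y_{\mathbf{p}}$ by $\ell_j$
gives compatible automorphisms of the spaces in \eqref{eqn:gram} over $B\OO(n)$ and $B\OO$.  We pass to the
generalized eigenspaces for the eigenvalue $\ell_1 \cdots \ell_N$.  In the two homology groups above, these are
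$B_J$ and $T_J(V)$, and both lie in degree $N$.  The corresponding summands of the two Serre spectral sequences
therefore have a single row.  In degree $t+N$, the resulting summand of \eqref{eqn:gram} is the map
\[\HH_t(\OO(n);T_J(V)) \longrightarrow \HH_t(\OO;\Q) \otimes B_J\]
induced by the map of fibers $c'\colon T_J(V) \rightarrow B_J$.

It remains to identify $c'$.  By the formula for the Gram map, the component $BV \times BV \rightarrow K(\R,2)$
indexed by $j<k$ takes $v_j \otimes v_k \in \HH_2(BV \times BV)$ to $\pm 2 (v_j \cdot v_k)$.  A map of spaces
respects the coproduct on homology.  The $\mu$-component of $c'$ is therefore $\pm 2^{N/2}$ times the
$\mu$-component of $c$, so $c'$ and $c$ differ by an automorphism of $B_J$.
\end{proof}

\subsection{Exterior powers over the reals}
The field $\R$ is a filtered colimit of smooth $\Q$-algebras.  The Hochschild--Kostant--Rosenberg theorem thus
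gives an isomorphism of algebras
\[\Tor_{\ast}^{\R \otimes \R}(\R,\R) \cong \Omega^{\ast}.\]
In degree $1$ this is the identification $\Omega^1 = I/I^2$, where $I = \ker(\R \otimes \R \rightarrow \R)$.  Exchanging the
two factors of $\R \otimes \R$ acts by $-1$ on $I/I^2$, and hence by $(-1)^t$ on $\Omega^t$.

\begin{proof}[Proof of Theorem \ref{maintheorem:twisted}]
Let $V=\R^n$.  On bar complexes, $c$ induces a map of complexes of $R_J$-modules
\[\CC_{\bullet}(\OO(n);T_J(V)) \longrightarrow \CC_{\bullet}(\OO;\Q) \otimes B_J.\]
By Proposition \ref{proposition:contraction}, its cone has no homology in degrees at most $n-|J|$.  This remains
true after taking the derived tensor product along the multiplication map $R_J \rightarrow \R$.  The source is a
complex of free $R_J$-modules, and $T_J(V) \otimes_{R_J} \R$ is the real tensor power $V^{\otimes_{\R} J}$.  For the
target, write $R_J = \bigotimes_{e \in \mu} (\R \otimes \R)$ on the summand indexed by $\mu$ and use the K\"unneth
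formula.  We obtain a map
\begin{equation}
\label{eqn:tensorpowers}
\HH_{\ast}(\OO(n);V^{\otimes_{\R} J}) \longrightarrow \HH_{\ast}(\OO;\Q) \otimes \bigoplus_{\mu} \left(\Omega^{\ast}\right)^{\otimes_{\R} \mu}
\end{equation}
that is an isomorphism in degrees less than $n-|J|$ and a surjection in degree $n-|J|$.

This construction is natural under bijections of $J$.  It is also multiplicative.  Indeed, on
$T_J(V) \otimes T_{J'}(V') \subset T_{J \sqcup J'}(V \oplus V')$, every contraction that pairs an element of $J$
with one of $J'$ vanishes, so $c$ restricts to $c \otimes c$.

Now tensor \eqref{eqn:tensorpowers} with the sign representation of the symmetric group on $J$ and take coinvariants.
The source becomes $\HH_{\ast}(\OO(n);\wedge^{|J|} V)$.  In the target, the symmetric group acts transitively on
the $\mu$.  A transposition within a pair is odd and acts on $\Omega^t$ by $(-1)^t$, so only forms of odd degree
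survive.  A permutation of the pairs is even and acts with Koszul signs, so the surviving forms anticommute.
The target thus becomes the part of first degree $|J|$ in the algebra described in the theorem, with the
stated product.  Letting $n$ tend to infinity identifies this algebra with $\bM$.
\end{proof}

\subsection{Rotations}
Let $\kappa\colon \bM_{2,t} \rightarrow \Omega^t$ be the projection that kills the homology of $\OO$ in positive degrees.

\begin{lemma}
\label{lemma:rotations}
For $t$ odd, the composition $\HH_t(\OO(2);\wedge^2 \R^2) \rightarrow \bM_{2,t} \stackrel{\kappa}{\rightarrow} \Omega^t$
is surjective.
\end{lemma}
\begin{proof}
Identify $\R^2$ with $\C$ and let $G = \SO(2)$ be the unit circle.  The space $T = \C \otimes \C$ is a commutative
ring, and $g \in G$ acts on it as multiplication by $g \otimes g$.  The contraction $c\colon T \rightarrow \R$ is the
real part of the $G$-invariant ring homomorphism $f\colon T \rightarrow \C$ given by $f(v \otimes w) = v \overline{w}$.
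The shuffle product makes $\CC_{\bullet}(G;T)$ into a commutative differential graded algebra over $\R \otimes \R$, and $f$
induces a map of such algebras from it to $\C$.  Taking the derived tensor product with $\R$, we get a ring homomorphism
\[f_{\ast}\colon \HH_{\ast}(G;\C \otimes_{\R} \C) \longrightarrow \Tor_{\ast}^{\R \otimes \R}(\C,\R) = \C \otimes_{\R} \Omega^{\ast}.\]
On the summand $\HH_{\ast}(G;\wedge^2 \R^2)$, its real part is the map in the lemma, up to a nonzero constant.

The $G$-invariants of $\C \otimes_{\R} \C$ form a direct factor of this ring, which $f$ identifies with $\C$.  Under
this identification $\wedge^2 \R^2$ is the imaginary axis.  So $f_{\ast}$ restricts to a map of $\C$-algebras
\[\C \otimes \wedge^{\ast}_{\Q}(G \otimes_{\mathbb{Z}} \Q) \longrightarrow \C \otimes_{\R} \Omega^{\ast}.\]
To compute it in degree $1$, let $e \in T$ lift the unit of the invariant factor.  The chain $[g] \otimes e$ has boundary
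$\pm (g^{\pm 1} \otimes g^{\pm 1}-1)e \in I \cdot T$, with signs depending on conventions.  The element $f_{\ast}(g)$ is
the image of this boundary under
\[I \cdot T = I \otimes_{\R \otimes \R} T \stackrel{f}{\longrightarrow} I \otimes_{\R \otimes \R} \C = \C \otimes_{\R} \Omega^1.\]
This map is the restriction of the derivation $v \otimes w \mapsto \overline{w}\,dv$ along $f$.  Since $f(e)=1$ and
$f(g \otimes g)=1$, we get $f_{\ast}(g) = \pm dg/g$.

For $g = x+\sqrt{-1}\,y$ we have $dg/g = \sqrt{-1}\,\theta(g)$, where $\theta(g) = x\,dy-y\,dx$.  Since $x\,\theta(g) = dy$,
the forms $\theta(g)$ span $\Omega^1$.  By multiplicativity,
\[f_{\ast}\left(\sqrt{-1} \otimes g_1 \wedge \cdots \wedge g_t\right) = \pm \left(\sqrt{-1}\right)^{t+1} \theta(g_1) \wedge \cdots \wedge \theta(g_t).\]
For $t$ odd these forms are real, and they span $\Omega^t$.
\end{proof}

\section{Stability II: arbitrary polytopes}
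\label{section:stabilitytwo}

\subsection{High weights}
Theorem \ref{maintheorem:stable} will be deduced from the following result, which says that the Dehn invariants
detect the upper half of the decomposition \eqref{eqn:weights}.

\begin{theorem}
\label{theorem:highweight}
For $n/2 < q \leq n$, the map $D_q\colon \HH_0(\OO(n);L_q(\R^n)) \rightarrow \R \otimes \cA_{n-q}(\R)$ is injective.
\end{theorem}
\begin{proof}
Let $r=n-q$, so $q \geq r+1$.  Let $Z_r(V)$ be the kernel of $\partial\colon C^0_r(V) \rightarrow C^1_r(V)$.  This is
natural in $V$, and by Lemma \ref{lemma:resolution} it equals $L_{\dim V - r}(V)$ when $\dim V>r$.

\begin{stepsb}
The map $\HH_0(\OO(n);Z_r(\R^n)) \rightarrow \colim_k \HH_0(\OO(k);Z_r(\R^k))$ is an isomorphism.
\end{stepsb}

By \eqref{eqn:e1} and Theorem \ref{maintheorem:twisted}, for each $i$ the map
\[\HH_t(\OO(n);C_r^i(\R^n)) \longrightarrow \colim_k \HH_t(\OO(k);C_r^i(\R^k))\]
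is an isomorphism for $t<q$ and a surjection for $t=q$.  Its relative homology thus vanishes for $t \leq q$.  Since
$0 \leq i \leq r$, the relative version of \eqref{eqn:ss} shows that the relative homology with coefficients in
$Z_r$ vanishes in degrees at most $q-r$.  This includes degrees $0$ and $1$, which proves the step.

It is now enough to show that in the colimit over $k$ of the spectral sequences \eqref{eqn:ss}, the third page
is concentrated in the column $i=0$.  We will do this for all $r$ at once.  Define
\[\bE^i = \bigoplus_{r \geq i} \colim_k \HH_{\ast}(\OO(k);C_r^i(\R^k)) \quad \text{and} \quad \bE = \bigoplus_{i \geq 0} \bE^i.\]
The odd columns vanish for every $k$, so $d_1=0$ and $\bE$ is also the second page.  Write $d$ for $d_2$.  It preserves $r$,
raises $i$ by $2$, and raises the homological degree $t$ by $1$.

\begin{stepsb}
The space $\bE$ is an $\R$-algebra that is graded commutative with respect to $t$, and $d$ is a derivation.  It contains
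$\bM$ as a subalgebra, and multiplication gives an isomorphism $\bE^0 \otimes_{\bM_{0,\ast}} \bM \cong \bE$.
\end{stepsb}

For Euclidean spaces $V$ and $V'$, define
\[C_r^i(V) \otimes_{\R} C_{r'}^{i'}(V') \rightarrow C_{r+r'}^{i+i'}(V \oplus V'), \qquad
(\langle C \rangle \otimes \eta) \cdot (\langle C' \rangle \otimes \eta') = \langle C \times C' \rangle \otimes (\eta \wedge \eta').\]
This is well defined by Theorem \ref{theorem:steinberg}.  It is associative, and it is commutative up to the sign $(-1)^{ii'}$.
A ray of $C \times C'$ is a ray of $C$ or of $C'$, and in the first case its angle is $\angle(\rho,C) \times C'$.  So
\eqref{eqn:differential} gives
\[\partial(x \cdot y) = \partial x \cdot y + (-1)^i x \cdot \partial y.\]
Together with the maps $\OO(k) \times \OO(k') \rightarrow \OO(k+k')$, these products thus give pairings of the spectral
sequences \eqref{eqn:ss} that satisfy the Leibniz rule.  Permutation matrices act trivially on homology, so the pairings
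pass to a graded commutative product on $\bE$.

Since $C_i^i(V) = \wedge^i V$, the part of $\bE$ with $r=i$ is $\bM$.  The isomorphism \eqref{eqn:e1} is by construction
the product of a class with coefficients in $C^0_{r-i}(\R^{r-i})$ and a class with coefficients in $C^i_i(\R^{q+i})$.
In the colimit, multiplication therefore gives an isomorphism
\[\Big(\bigoplus_{j \geq 0} \HH_{\ast}(\OO(j);\St(\R^j))\Big) \otimes \bM_{i,\ast} \cong \bE^i.\]
Comparing this with the case $i=0$ finishes the step.

\begin{stepsb}
There are elements $h_{\alpha} \in \bE^0$ with $r=2$ and with $t$ even such that $\bE$ is the exterior algebra over $\bE^0$
on the elements $\omega_{\alpha} = d h_{\alpha}$.
\end{stepsb}

Up to signs, the complex $C_2^{\bullet}(\R^2)$ is obtained by tensoring the exact sequence
\[0 \longrightarrow \St(\R^2) \longrightarrow \Fl_2(\R^2) \longrightarrow \Fl_1(\R^2) \longrightarrow 0\]
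with $\R$.  Its spectral sequence thus converges to zero.  The middle column vanishes, so
\[d_2\colon \HH_{t-1}(\OO(2);C_2^0(\R^2)) \longrightarrow \HH_t(\OO(2);\wedge^2 \R^2)\]
is an isomorphism.  By Lemma \ref{lemma:rotations}, we can therefore choose homogeneous $h_{\alpha}$ as in the statement
such that the $\kappa(d h_{\alpha})$ form a basis of $\Omega^1 \oplus \Omega^3 \oplus \cdots$.  The $\omega_{\alpha}$ are then
a basis for the free module $\bM_{2,\ast}$ over the connected graded algebra $\bM_{0,\ast} = \HH_{\ast}(\OO;\R)$.  By
Theorem \ref{maintheorem:twisted}, the algebra $\bM$ is the exterior algebra over $\bM_{0,\ast}$ on the $\omega_{\alpha}$.
Now apply the previous step.

\begin{stepsb}
The cohomology of $(\bE,d)$ is concentrated in $\bE^0$.
\end{stepsb}

For $x \in \bE^0$, write $dx = \sum_{\alpha} \omega_{\alpha} \cdot \partial_{\alpha}(x)$ with $\partial_{\alpha}(x) \in \bE^0$.  This is
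a finite sum.  The operators $\partial_{\alpha}$ have the following properties.
\begin{itemize}
\item They commute with each other, since $d^2=0$.
\item They satisfy $\partial_{\alpha}(h_{\beta} x) = h_{\beta} \partial_{\alpha}(x) + \delta_{\alpha \beta} x$, by the Leibniz rule.
\item They lower $r$ by $2$, so for a given $x$ only finitely many monomials $\partial^{\mathbf{a}}$ in them have
$\partial^{\mathbf{a}} x \neq 0$.
\end{itemize}
Let $\bE^{00}$ be their common kernel.  The operator
$p(x) = \sum_{\mathbf{a}} (-h)^{\mathbf{a}} \partial^{\mathbf{a}} x / \mathbf{a}!$ takes values in $\bE^{00}$, and we have
Taylor's formula
\[x = \sum_{\mathbf{a}} h^{\mathbf{a}}\, p(\partial^{\mathbf{a}} x) / \mathbf{a}!.\]
Applying the $\partial_{\alpha}$ shows that an expansion in the $h^{\mathbf{a}}$ with coefficients in $\bE^{00}$ is unique.
Thus $\bE^0 = \bE^{00} \otimes_{\R} \R[h_{\alpha}]$ and $\partial_{\alpha} = \partial/\partial h_{\alpha}$.  It follows that
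$(\bE,d)$ is the tensor product of $\bE^{00}$ with the de Rham complex of the polynomial ring $\R[h_{\alpha}]$.  The
Poincar\'{e} lemma completes the step, and with it the proof.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem \ref{maintheorem:stable}]
Set $P' = P \times [0,1]^{n-1}$ and $Q' = Q \times [0,1]^{n-1}$.  These lie in $\R^{2n-1}$.  Apply Lemma \ref{lemma:prism}
a total of $n-1$ times.  We see that $\Had_q(P')=0$ for $q \leq n-1$, and that $D_{q+n-1}(P') = D_q(P)$ for
$1 \leq q \leq n$.  The same holds for $Q'$.  In particular, if $P'$ and $Q'$ are scissors congruent, then $P$ and $Q$
have the same Dehn invariants.

Conversely, suppose that $P$ and $Q$ have the same Dehn invariants.  Decompose $[P']-[Q']$ using \eqref{eqn:weights}.  The
components with $q \leq n-1$ vanish.  The others have $q > (2n-1)/2$ and lie in the kernel of $D_q$, so they vanish by
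Theorem \ref{theorem:highweight}.  Thus $[P']=[Q']$, and Zylev's theorem shows that $P'$ and $Q'$ are scissors congruent.
\end{proof}

\section{Spherical and hyperbolic polytopes}
\label{section:noneuclidean}

In this final section $F=\bbk$.  For a Euclidean or Lorentzian space $V$ of even dimension $n \geq 2$, set
\[N(V) = \HH_{n-1}(G(V);\ori(V)).\]

\subsection{Arithmetic input}
We will use two theorems about a number field $K$.  Let $r_1$ and $r_2$ be its numbers of real and complex places.

\begin{theorem}[{Borel--Yang \cite{BorelYang}}]
\label{theorem:borelyang}
Let $\mathbf{G}$ be a simply connected semisimple group over $K$.  Then the restriction map
$\HH_c^{\ast}(\prod_{v \mid \infty} \mathbf{G}(K_v);\R) \rightarrow \HH^{\ast}(\mathbf{G}(K);\R)$ is an
isomorphism.\footnote{They treat absolutely almost simple groups.  In general $\mathbf{G}$ is a product of Weil
restrictions of such groups, and we apply the K\"unneth formula.}
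\end{theorem}

Recall that the continuous cohomology of a connected semisimple Lie group with finite center is the cohomology of the
compact dual of its symmetric space.  For a complex group, this dual is the compact form.  For $m \geq 2$, let
$b \in \HH_c^{2m-1}(\SL(\C);\R) = \HH^{2m-1}(\SU;\R)$ be the suspension of the component $\ch_m$ of the Chern character.
This class is primitive.  For a field $L$, we identify $\KK_{2m-1}(L) \otimes \Q$ with the indecomposables of
$\HH_{\ast}(\SL(L);\Q)$ in degree $2m-1$.  Each embedding $\tau\colon L \rightarrow \C$ thus gives a linear functional
$\tau^{\ast} b$ on it.

\begin{theorem}[{Borel \cite{Borel}}]
\label{theorem:ranks}
For $m \geq 2$, the dimension of $\KK_{2m-1}(K) \otimes \Q$ is $r_2$ if $m$ is even and $r_1+r_2$ if $m$ is odd.
\end{theorem}

\subsection{Homology twisted by the orientation}
The use of half-spin representations in the next proof follows Goncharov \cite{Goncharov}.

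\begin{proposition}
\label{proposition:gap}
Let $V$ be a Euclidean or Lorentzian space over $\bbk$ of dimension $n=2m \geq 2$, and let $\epsilon$ be as in
Theorem \ref{maintheorem:goncharov}.
\begin{itemize}
\item[(i)] We have $\HH_t(G(V);\ori(V))=0$ for $t<n-1$ and for $t=n$.
\item[(ii)] We have $N(V) \cong (\KK_{2m-1}(\oQ) \otimes \Q)^{\epsilon}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $G_0 \subset G(V)$ be the kernel of the determinant.  Then $\HH_{\ast}(G(V);\ori(V))$ is the $(-1)$-eigenspace in
$\HH_{\ast}(G_0;\Q)$ of the reflection in a positive vector.

Suppose that $m=1$.  The group $G_0$ is the unit circle in $\oQ^{\times}$ in the Euclidean case and is $\bbk^{\times}_{>0}$
in the Lorentzian case.  The reflection acts by inversion.  The eigenspace is thus the sum of the odd exterior powers of
$G_0 \otimes_{\mathbb{Z}} \Q = (\KK_1(\oQ) \otimes \Q)^{\epsilon}$, which proves both assertions.

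Assume now that $m \geq 2$.  Choose a basis in which the form is diagonal with entries $\pm 1$, and use a coordinate
reflection.  Let $\mathbf{G}$ be the spin group of this form over $\Q$.  Since $\bbk$ is real closed,
$G_0 = \mathbf{G}(\bbk)/\{\pm 1\}$.  So $\HH_{\ast}(G(V);\ori(V))$ is the colimit of the eigenspaces
$\HH_{\ast}(\mathbf{G}(K);\Q)^-$ over the number fields $K \subset \R$.  By Theorem \ref{theorem:borelyang}, the ring
$\HH^{\ast}(\mathbf{G}(K);\R)$ is a tensor product of the following factors.
\begin{itemize}
\item Each complex place $v$ contributes the cohomology of the compact group $\Spin(2m)$.  This is an exterior algebra on
classes of degrees $3,7,\ldots,4m-5$ that the reflection fixes, and a class $e_v$ of degree $2m-1$ that it negates.
The class $e_v$ is the suspension of the Euler class, and is pulled back from $S^{2m-1}$.
\item In the Lorentzian case, each real place $v$ contributes the cohomology of $S^{2m-1}$.  The reflection negates its
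generator $e_v$.  In the Euclidean case, the real places contribute nothing.
\end{itemize}
A monomial in the $(-1)$-eigenspace contains some $e_v$, and every generator has degree at least $3$.  This proves (i).
It also shows that the $e_v$ are a basis for the real dual of $N_K = \HH_{2m-1}(\mathbf{G}(K);\Q)^-$.  So $N_K$ has
dimension $r_2$ in the Euclidean case and $r_1+r_2$ in the Lorentzian case.

For (ii), let $L = K(\sqrt{-1})$.  The group $\mathbf{G}$ splits over $\Q(\sqrt{-1})$, so its half-spin representations
give homomorphisms $s^+,s^-\colon \mathbf{G}(K) \rightarrow \SL(L)$.  Let
\[\phi_K\colon N_K \longrightarrow \KK_{2m-1}(L) \otimes \Q\]
be $s^+_{\ast}-s^-_{\ast}$ followed by the projection to the indecomposables.  The signed discriminant of our form is
$\epsilon$.  Complex conjugation thus fixes the isomorphism classes of $s^+$ and $s^-$ if $\epsilon=1$ and exchanges them
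if $\epsilon=-1$.  Hence $\phi_K$ lands in the $\epsilon$-eigenspace.

We claim that $\phi_K$ is injective.  In terms of the Chern roots $\pm x_1,\ldots,\pm x_m$,
\[\ch(s^+)-\ch(s^-) = \prod_{j=1}^m \left(e^{x_j/2}-e^{-x_j/2}\right) = x_1 \cdots x_m + \text{higher terms}.\]
The leading term is the Euler class.  If $\tau\colon L \rightarrow \C$ lies over a complex place $v$ of $K$, it follows
that $\tau^{\ast} b \circ \phi_K$ is a nonzero multiple of $e_v$.  The same holds at a real place in the Lorentzian case.
Indeed, the inclusion $\SO(2m-1,1) \rightarrow \SO(2m,\C)$ induces on compact duals the map $S^{2m-1} \rightarrow \SO(2m)$
that takes $x$ to the product of the reflections in $x$ and in a basepoint.  Its composition with the projection
$\SO(2m) \rightarrow S^{2m-1}$ has degree $\pm 2$.  Every $e_v$ thus vanishes on the kernel of $\phi_K$, which proves the claim.

By Theorem \ref{theorem:ranks}, the space $\KK_{2m-1}(L) \otimes \Q$ has dimension $r_1+2r_2$.  By the transfer, its
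conjugation-invariant part is $\KK_{2m-1}(K) \otimes \Q$.  The eigenvalue $(-1)^m$ therefore has multiplicity $r_2$, and the
eigenvalue $(-1)^{m+1}$ has multiplicity $r_1+r_2$.  So $\phi_K$ is an isomorphism onto the $\epsilon$-eigenspace.  Taking
the colimit over $K$ gives (ii).
\end{proof}

\subsection{The Dehn complex}

\begin{proof}[Proof of Theorem \ref{maintheorem:goncharov}]
Let $n=2m$.  Write $V_k$ for the $k$-dimensional Euclidean or Lorentzian space, according to the geometry $X$, and write
$W_k$ for the $k$-dimensional Euclidean space.  For a sequence $\mathbf{n} = (n_1,\ldots,n_{\ell})$ of positive even integers, set
\[N(\mathbf{n}) = N(V_{n_1}) \otimes N(W_{n_2}) \otimes \cdots \otimes N(W_{n_{\ell}}).\]

\begin{stepsc}
The space $\cP(V_n)$ has a finite increasing filtration whose $\ell^{\text{th}}$ graded piece is the direct sum of the
$N(\mathbf{n})$ over all $\mathbf{n}$ of length $\ell$ and sum $n$.
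\end{stepsc}

Filter the total complex of $\CC_{\bullet}(G(V_n);\Fl_{\bullet}(V_n))$ by the length of a flag.  By Theorem
\ref{theorem:steinberg}, its homology in degree $n$ is $\cP(V_n)$.  The orbits of flags are classified by the dimensions
$n_1,\ldots,n_{\ell}$ of the successive quotients, and the stabilizers are the groups
$G(V_{n_1}) \times G(W_{n_2}) \times \cdots \times G(W_{n_{\ell}})$.  The spectral sequence of the filtration thus has
\[E^1_{\ell,\ast} = \bigoplus_{n_1+\cdots+n_{\ell}=n} \HH_{\ast}(G(V_{n_1});\ori) \otimes \HH_{\ast}(G(W_{n_2});\ori)
\otimes \cdots \otimes \HH_{\ast}(G(W_{n_{\ell}});\ori).\]
If some $n_j$ is odd, then since $n$ is even this happens for some $j \geq 2$, and the summand vanishes by the center kills
lemma.  If all the $n_j$ are even, then Proposition \ref{proposition:gap} says that the $j^{\text{th}}$ factor is
concentrated in degree $n_j-1$ and in degrees at least $n_j+1$.

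It follows that $E^1$ vanishes in total degrees less than $n$ and in total degree $n+1$, and that in total degree $n$ it is
the direct sum of the $N(\mathbf{n})$.  No differential can enter or leave total degree $n$, which proves the step.

\begin{stepsc}
The Dehn invariant preserves these filtrations.  On the associated graded, it takes $y_1 \otimes \cdots \otimes y_{\ell} \in N(\mathbf{n})$ to
\[\sum_{s=1}^{\ell-1} \pm (y_1 \otimes \cdots \otimes y_s) \otimes (y_{s+1} \otimes \cdots \otimes y_{\ell}).\]
\end{stepsc}

By \eqref{eqn:cut}, the components of $\Delta$ are induced by the equivariant chain maps $\delta_a$, and these preserve the total
length of a flag.  By Shapiro's lemma and the Eilenberg--Zilber theorem, the bar complex of $G(V_n)$ with coefficients in the
target of $\delta_a$ is filtered quasi-isomorphic to the tensor product of the filtered complexes for $V_a$ and $W_{n-a}$.  We are
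working over a field, so its spectral sequence is the tensor product of theirs.

The map $\delta_a$ kills an orbit of flags unless $n_1+\cdots+n_s=a$ for some $s$.  In that case it maps the orbit bijectively to
an orbit of pairs of flags with the same stabilizer.  On $E^1$ it is therefore, up to sign, the map that cuts a tensor after its
$s^{\text{th}}$ factor.

\begin{stepsc}
The cohomology of $\cD^{\bullet}(X^{n-1})$ is $N(V_n)$, in degree $1$.
\end{stepsc}

Give each term of the Dehn complex the tensor product filtration.  Apply the first two steps to both $X$ and the sphere.  They
show that the associated graded complex is a direct sum of complexes indexed by the sequences $\mathbf{n}$ with sum $n$.  If
$\mathbf{n}$ has length $\ell$, then its complex has a copy of $N(\mathbf{n})$ in degree $|S|+1$ for each set of cuts
$S \subset \{1,\ldots,\ell-1\}$.  The differential is a signed sum of the identity maps that add one element to $S$.

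If $\ell \geq 2$, then adding the element $1$ exhibits this complex as the mapping cone of an isomorphism, so it is acyclic.
If $\ell=1$, then it is $N(V_n)$ in degree $1$.  The filtration is finite, so the step follows.  The theorem now follows from
Proposition \ref{proposition:gap}.(ii).
\end{proof}

\end{document}
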